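\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Stochastic model reduction without closure]{Stochastic model reduction without stochastic closure:\\ climate equations with a typical quadratic nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive stochastic climate equations of Majda--Timofeyev--Vanden-Eijnden type from deterministic quadratic systems. The self-interaction of the $N$ unresolved variables is a typical energy-conserving quadratic map. It is not replaced by noise, and no ergodicity is assumed. The limit holds with full feedback when $N$ is exponentially large in the scale separation, and without feedback when $N$ is polynomially large. The main step shows that Kraichnan's direct interaction equation governs the unresolved flow up to times polynomial in $N$. The customary Ornstein--Uhlenbeck closure turns out to be exact for couplings linear in the unresolved variables. It underestimates the effect of quadratic couplings by a universal factor of at least $\pi^2/8$.
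\end{abstract}

\maketitle

\section{Introduction}

This paper is about the origin of the noise in stochastic climate models. Hasselmann \cite{Ha} proposed that slow climate variables experience the fast, deterministic weather as a random force. Majda, Timofeyev and Vanden-Eijnden \cite{MTV1,MTV2} developed this idea for evolution equations with an energy-conserving quadratic nonlinearity. The state is split into \emph{climate variables} $X$ and \emph{unresolved variables} $Y$, and at climate time the equations take the form
\begin{align}
\dot X&=F^1_t+A^1_1X+B^1_{11}(X,X)+\eps^{-1}\big[A^1_2Y+B^1_{12}(X,Y)+B^1_{22}(Y,Y)\big],\label{eq:iX}\\
\dot Y&=\eps^{-1}\big[f^2_{t/\eps}+A^2_1X+B^2_{11}(X,X)+A^2_2Y+B^2_{12}(X,Y)\big]+\eps^{-2}B^2_{22}(Y,Y).\label{eq:iY}
\end{align}
Here the $A$'s are linear, the $B$'s are bilinear, and $\eps\ll1$. The aim is a closed equation for $X$ as $\eps\downarrow0$.

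The standard procedure \cite{MTV1} starts from a postulate, the \emph{stochastic closure}. If the unresolved modes are normalized to have unit variance, it says that
\begin{equation}\label{eq:closure}
\eps^{-2}B^2_{22}(Y,Y)\quad\text{may be replaced by}\quad-\mu\eps^{-2}Y+\sqrt{2\mu}\,\eps^{-1}\dot W
\end{equation}
for some $\mu>0$. Assing, Flandoli and Pappalettera \cite{AFP} adopt a closure of this kind in Hilbert space. They prove that $X$ converges to a diffusion when the terms $f^2$, $A^2_2$ and $B^2_{12}$ are absent. Later work reaches the equations of fluid dynamics \cite{DP}, again with noise and damping inserted in the fast equation.

Whether the original system \eqref{eq:iX}, \eqref{eq:iY} has a stochastic limit is a different question. In \cite{MTV2} a limit is computed formally, on the assumption that the flow of $B^2_{22}$ is ergodic and mixing. Rigorous deterministic homogenization \cite{Do,KM} rests on hyperbolicity of the fast flow, which is not known for Galerkin fluid models or for typical quadratic fields. The heat bath models of \cite{FKM} need no such hypothesis, but their baths are linear.

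We answer the question for \emph{most} self-interactions in high dimension. Let $Y\in\R^N$, and draw $B^2_{22}$ once from the isotropic Gaussian law on the space of all energy-conserving quadratic maps. After that the system is a fixed ordinary differential equation, and only the initial value of $Y$ is random. We obtain three results.

First, $X$ converges in law to an explicit diffusion (Theorem \ref{thm:main}). Every term in \eqref{eq:iX}, \eqref{eq:iY} may be present, provided that the couplings involve a fixed number of unresolved modes and $\log N\gg\eps^{-2}$. If $Y$ evolves autonomously, as in the abstract theorem of \cite{AFP}, a power of $1/\eps$ suffices for $N$.

Second, the coefficients of the diffusion depend on the self-interaction only through one universal function, the solution of
\begin{equation}\label{eq:dia}
C'(t)=-\int_0^tC(t-s)^2\,C(s)\,ds,\qquad C(0)=1.
\end{equation}
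This is the equilibrium direct interaction equation, which Kraichnan \cite{Kr} and Betchov \cite{Be} obtained formally for randomly coupled systems. We prove that $C$ is integrable, and that it describes single trajectories of the unresolved flow up to times $N^{1/100}$ (Theorem \ref{thm:long}).

Third, we determine when the closure is right (Theorem \ref{thm:climate}). For one universal value of $\mu$ it gives the correct limit whenever $B^1_{22}=0$. With that value, the drift and the noise variance which it attributes to $B^1_{22}$ are too small by a factor of at least $\pi^2/8$.

The main difficulty is the polynomial time scale. Rigorous mean-field limits for disordered dynamics usually concern bounded times \cite{BDG,DGPZ}, although polynomially many steps have been reached for certain estimation algorithms \cite{LW}. Our flow has no damping. Its available stability bound is exponential in time and becomes useless at times of order $\log N$. Moreover, energy conservation correlates the coupling tensor with its transposes, which produces the memory in \eqref{eq:dia}. Computing this memory by Gaussian conditioning involves the inverses of extremely singular Gram matrices.

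We use a geometric argument instead. The trajectory $y_t$ and its tensor square $y_t\otimes y_t$ have almost the same Frenet curvatures, up to a shift of index. This remains true after projecting away a long piece of the future. It follows that the velocities $\dot y_t$, moved to a common point by parallel transport, have almost the same inner products as the tensors $y_t\otimes y_t$. This statement implies \eqref{eq:dia}. The conditioning lemma that we use is Bolthausen's technique \cite{Bo}, and the identity \eqref{eq:mori} is a pathwise form of Mori's equation \cite{Mo}.

Section \ref{sec:not} contains the statements, and Section \ref{sec:C} the analysis of \eqref{eq:dia}. The long-time theorem is proved in Section \ref{sec:long} and the diffusion limit in Section \ref{sec:weak}. Section \ref{sec:clim} returns to \eqref{eq:iX}, \eqref{eq:iY}.

\section{Notation and main results}\label{sec:not}

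Let $G_{ijk}$, $1\le i,j,k\le N$, be independent standard Gaussian variables. Let $\mathrm{Sym}_N$ be the space of symmetric matrices with the Hilbert--Schmidt product, and write $(u\otimes v)w=\ip vw u$. Define
\[
(BQ)_i=\frac1{\sqrt{2N}}\sum_{j,k}(G_{ijk}-G_{jik})Q_{jk}\quad(Q\in\mathrm{Sym}_N),\qquad
B(u,v)=\tfrac12B(u\otimes v+v\otimes u).
\]
Then $\ip{B(y,y)}y=0$ for every $y$, and
\begin{equation}\label{eq:cov}
N\,\E\big[\ip u{BQ}\ip{u'}{BQ'}\big]=\ip u{u'}\ip Q{Q'}-\ip{Qu'}{Q'u}.
\end{equation}
The right-hand side is $3/2$ times the form of the orthogonal projection of $\R^N\otimes\mathrm{Sym}_N$ onto the tensors whose full symmetrization vanishes. So $B$ is an isotropic Gaussian element of the space of energy-conserving quadratic maps. In particular, its law is invariant under rotations of $\R^N$.

\begin{prop}\label{prop:C}
Equation \eqref{eq:dia} has a unique solution on $[0,\infty)$. Its even extension is positive definite, and $\int_0^\infty|C|<2$. The constants
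\begin{equation}\label{eq:tau}
\tau_1=\int_0^\infty C(t)\,dt,\qquad\tau_2=\int_0^\infty C(t)^2\,dt
\end{equation}
satisfy $\tau_1\tau_2=1$ and $\tau_2\ge\pi/4$.
\end{prop}

Fix $d,m\ge1$, $T>0$ and $x_0\in\R^d$. Let $\Pi:\R^N\to\R^m$ be the projection onto the first $m$ coordinates, and let $\mathbf f_1,\dots,\mathbf f_m$ be the standard basis of $\R^m$. We consider
\begin{align}
\dot X^\eps_t&=F(t,X^\eps_t)+\eps^{-1}\big[\sigma(X^\eps_t)\Pi Y^\eps_t+\beta(\Pi Y^\eps_t,\Pi Y^\eps_t)\big],\label{eq:X}\\
\dot Y^\eps_t&=\eps^{-2}N^{-1/2}B(Y^\eps_t,Y^\eps_t)+\eps^{-1}\Pi^*\big[\varphi(t/\eps)+g_0(X^\eps_t)+g_1(X^\eps_t)\Pi Y^\eps_t\big].\label{eq:Y}
\end{align}
We take $X_0^\eps=x_0$, and $Y_0^\eps$ uniform on the sphere of radius $\sqrt N$ and independent of $B$. With $\beta_{k\ell}=\beta(\mathbf f_k,\mathbf f_\ell)$, the reduced equation is the Stratonovich equation
\begin{equation}\label{eq:limit}
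\begin{split}
d\bar X_t&=\bar F(t,\bar X_t)\,dt+\sqrt{2\tau_1}\,\sigma(\bar X_t)\circ dW_t+2\sqrt{\tau_2}\sum_{k,\ell}\beta_{k\ell}\,d\bar W^{k\ell}_t,\qquad\bar X_0=x_0,\\
\bar F(t,x)&=F(t,x)+\tau_1\,\sigma(x)g_0(x)+2\tau_2\sum_k\beta\big(\mathbf f_k,g_1(x)\mathbf f_k\big),
\end{split}
\end{equation}
where the $W^k$ and $\bar W^{k\ell}$ are independent standard Wiener processes. Our assumptions are the following.
\begin{itemize}
\item[(\textbf{A1})] The maps $F:[0,T]\times\R^d\to\R^d$, $\sigma:\R^d\to\R^{d\times m}$, $g_0:\R^d\to\R^m$ and $g_1:\R^d\to\R^{m\times m}$ are smooth. The map $\varphi:[0,\infty)\to\R^m$ is bounded and continuous, and $t^{-1}\int_0^t\varphi\to0$ as $t\to\infty$.
\item[(\textbf{A2})] The map $\beta:\R^m\times\R^m\to\R^d$ is symmetric and bilinear, and $\sum_k\beta_{kk}=0$.
\item[(\textbf{A3})] The solution of \eqref{eq:limit} does not explode on $[0,T]$.
\end{itemize}

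\begin{thm}\label{thm:main}
Assume (A1)--(A3), and let $N=N_\eps$ satisfy one of the following as $\eps\downarrow0$:
\begin{itemize}
\item[(i)] $\eps^2\log N\to\infty$;
\item[(ii)] $\eps^{200}N\to\infty$, and $\varphi$, $g_0$, $g_1$ vanish.
\end{itemize}
Then, for every bounded continuous $\psi$ on $C([0,T],\R^d)$,
\[
\E[\psi(X^\eps)\mid B]\longrightarrow\E[\psi(\bar X)]\qquad\text{in probability.}
\]
\end{thm}

The conditional expectation averages over the initial condition only. The proof shows that $X^\eps$ explodes before time $T$ with vanishing probability, and on that event it may be defined arbitrarily.

Let $\Phi_t$ be the flow of $\dot y=B(y,y)$. Theorem \ref{thm:main} rests on the following result.

\begin{thm}\label{thm:long}
Let $y_0$ be uniform on the unit sphere and independent of $B$, and put $y_t=\Phi_t(y_0)$. For all large $N$, with probability at least $1-e^{-\sqrt N}$,
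\[
\sup_{0\le s,t\le N^{1/100}}\big|\ip{y_t}{y_s}-C(t-s)\big|\le N^{-1/10}.
\]
\end{thm}

\begin{rmk}
The exponents are not optimized. We do not prove that polynomial $N$ suffices in the presence of feedback. The theorems concern typical nonlinearities, and make no claim about a prescribed one such as a truncation of the Euler equations.
\end{rmk}

Below, $*$ is convolution on $[0,\infty)$, and $P_V$, $P_V^\perp$ are the orthogonal projections onto a subspace $V$ and its complement. Constants in $\lesssim$ and $O(\cdot)$ do not depend on $N$ or $\eps$.

\section{Decay of correlations}\label{sec:C}

This section proves Proposition \ref{prop:C}. We first construct $C$, and then compare it with a Gaussian function.

\subsection{Construction}
For continuous $K$, let $R_K$ solve $R'=-K*R$ with $R(0)=1$. Then
\begin{equation}\label{eq:voc}
f'=-K*f+h\quad\Longrightarrow\quad f=f(0)R_K+R_K*h.
\end{equation}
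In particular, $R_K-R_{\tilde K}=-R_K*(K-\tilde K)*R_{\tilde K}$. With Gronwall's lemma, this gives uniqueness for \eqref{eq:dia}.

Consider the functions $K(t)=\ip{e^{tA}\xi}\xi$, where $A$ is a skew matrix of any size and $|\xi|=1$. They are even, positive definite and bounded by one, and their class is closed under products. Adjoin a unit vector $e$ orthogonal to the underlying space, and put $\tilde A=A+\xi\otimes e-e\otimes\xi$. Eliminating the component orthogonal to $e$ shows that $R_K(t)=\ip{e^{t\tilde A}e}e$, so $R_K$ lies in the same class. The curve $e^{t\tilde A}e$ has unit speed on the unit sphere, so $R_K(t)\ge\cos t$ on $[0,\pi]$.

Now iterate the map $f\mapsto R_{f^2}$, starting from $f=1$. The iterates satisfy
\[
|f_{k+1}-f_k|(t)\le2\int_0^t(t-s)|f_k-f_{k-1}|(s)\,ds,
\]
and so converge locally uniformly to a solution $C$. It is positive definite, $|C|\le1$, and $\tau_2\ge\int_0^{\pi/2}\cos^2t\,dt=\pi/4$.

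\subsection{Integrability}
Let $C_0(t)=e^{-t^2/2}$ and $r=C_0'+C_0^2*C_0$. The function $u(s)=ts-3s^2/2$ satisfies $\int_0^tu=0$, $\int_0^tu^2=t^5/30$ and $u\le t^2/6$. Since $r(t)=C_0(t)\int_0^t(e^u-1-u)\,ds$, we have
\[
0\le r(t)\le\frac{t^5}{60}e^{-t^2/3},\qquad\int_0^\infty r=-1+\int_0^\infty C_0^2\int_0^\infty C_0=\frac\pi{\sqrt8}-1<0.1108.
\]
Put $D=C-C_0$, $\Delta=C^2-C_0^2$ and $E=r+\Delta*C_0$. By \eqref{eq:voc},
\begin{equation}\label{eq:D}
D=-C*E,\qquad\text{and hence}\qquad|D(t)|\le\int_0^t|E|.
\end{equation}
As $|\Delta|\le2|D|$, this gives $|D(t)|\le t^6/360+2\int_0^t(t-s)|D(s)|\,ds$. The function $t^6/300$ is a supersolution on $[0,2]$, so $|D(t)|\le t^6/300$ there.

Suppose that $\int_0^{t_*}|\Delta|=1/6$ for some finite $t_*$, and take norms on $(0,t_*)$. Young's inequality gives
\[
\|E\|_1\le0.1108+\tfrac16\sqrt{\pi/2}<0.32,\qquad
\|D\|_2^2\le\|E\|_1^2\|C\|_2^2\le0.32^2\Big(\frac{\sqrt\pi}2+\frac16\Big)<0.108.
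\]
Next use \eqref{eq:D}, Fubini's theorem and $C_0(s+v)\le C_0(s)e^{-sv}$ to get
\[
\|C_0D\|_1\le\int_0^\infty r(s)\frac{C_0(s)}s\,ds+\int_0^{t_*}|\Delta(s)|\frac{C_0(s)}{s^2}\,ds.
\]
The first integral is at most $\frac1{60}\cdot\frac{3\sqrt\pi}8\,(6/5)^{5/2}<0.0175$. In the second, the range $s\ge2$ contributes at most $e^{-2}/24<0.0057$. For $s\le2$ we use $|\Delta|\le2C_0|D|+D^2$ and $s^4C_0(s)\le16e^{-2}$. This range contributes at most
\[
\frac2{300}\cdot\frac{3\sqrt\pi}8+\frac{16e^{-2}}{300^2}\cdot\frac{2^7}7<0.0049.
\]
Therefore $\|\Delta\|_1\le2\|C_0D\|_1+\|D\|_2^2<0.0562+0.108<1/6$, a contradiction.

So $\int_0^\infty|\Delta|\le1/6$ and $\int_0^\infty|E|<0.32$. From $C=C_0-C*E$ we obtain $\int_0^\infty|C|\le\sqrt{\pi/2}/0.68<2$. Finally, $C$ and $C'$ are both integrable, so $C(t)\to0$. Integrating \eqref{eq:dia} yields $\tau_1\tau_2=1$. \qed

\section{Long times}\label{sec:long}

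The proof of Theorem \ref{thm:long} has three parts. First, we reduce it to a statement about parallel transport. Second, we approximate the trajectory by one that can be computed from polynomially many evaluations of $B$. Third, we follow the Gram--Schmidt frames of these evaluations along the trajectory.

Put $L=N^{1/100}$ and $\delta=N^{-1/5}$, with $N$ large. Call an event \emph{negligible} if its probability is at most $\exp(-cN^{3/5})$ for an absolute constant $c>0$. This property survives unions of $\exp(O(L^4))$ events. By the Cauchy--Schwarz inequality, it also survives a change of measure whose density has $L^2$ norm $\exp(O(L\sqrt N))$.

There is an absolute constant $\Lambda\ge1$ such that, outside an event of probability $e^{-cN}$,
\begin{equation}\label{eq:norm}
|B(u,v)|\le\Lambda|u||v|\quad(u,v\in\mathbb C^N),\qquad|\operatorname{div}_yB(y,y)|\le\Lambda\sqrt N|y|\quad(y\in\R^N).
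\end{equation}
The first bound is the usual net argument, since $\ip w{B(u,v)}$ has variance at most $2/N$ for real unit vectors. The second holds because the divergence is a linear form in $y$ whose coefficients $(2N)^{-1/2}\sum_i(G_{iji}-G_{jii})$ are independent, with variance less than one. All events concerning the flow are tacitly intersected with \eqref{eq:norm}. On the unit sphere we then have, for $t\ge0$:
\begin{itemize}
\item[(F1)] $|\Phi_t(x)-\Phi_t(x')|\le e^{2\Lambda t}|x-x'|$;
\item[(F2)] $\Phi_\cdot(x)$ is holomorphic and bounded by $2$ within distance $1/(2\Lambda)$ of the real axis;
\item[(F3)] $\Phi_t$ multiplies the supremum of a density on the sphere by at most $e^{\Lambda t\sqrt N}$.
\end{itemize}

\subsection{Parallel transport}
Let $A(x)=B(x,x)\otimes x-x\otimes B(x,x)$, and let $O_{t,s}$ be the propagator of $\dot u=A(y_t)u$. It is orthogonal and maps $y_s$ to $y_t$. On $y_s^\perp$ it is parallel transport along the trajectory. Set
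\[
q(t,s)=\ip{y_t}{y_s},\qquad K(t,s)=\ip{\dot y_t}{O_{t,s}\dot y_s}.
\]
For fixed $t$, the vector $O_{s,t}\dot y_t$ is orthogonal to $y_s$, and its derivative in $s$ is $-K(t,s)y_s$. Integrate from $s$ to $t$ and take the inner product with $y_s$. This gives the exact identity
\begin{equation}\label{eq:mori}
\partial_tq(t,s)=-\int_s^tK(t,u)\,q(u,s)\,du.
\end{equation}

\begin{prop}\label{prop:K}
For each $t\in(0,L]$, outside a negligible event, $|K(t,0)-q(t,0)^2|\lesssim\delta L^8\log L$. The constants do not depend on $t$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:long}]
By (F3), the proposition also applies to the trajectory started at $y_s$. Both $K$ and $q$ are Lipschitz with constants depending only on $\Lambda$. A union bound over a grid of mesh $1/N$ therefore shows that, outside a negligible event,
\[
|K(t,s)-q(t,s)^2|\le\delta_1:=N^{-0.115},\qquad0\le s\le t\le L.
\]
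Let $\mathcal E(\tau)$ be the supremum of $|q(t,s)-C(t-s)|$ over those pairs with $t-s\le\tau$. In \eqref{eq:mori}, write $K(t,u)$ as $C(t-u)^2$ plus a remainder, and apply \eqref{eq:voc}. Since $|q|\le1$ and $\int_0^\infty|C|<2$,
\[
\mathcal E(\tau)\le2\int_0^\tau\big(\delta_1+2|C(v)|\mathcal E(v)+\mathcal E(v)^2\big)\,dv.
\]
As long as $\mathcal E\le1/L$, Gronwall's lemma gives $\mathcal E\le2e^{10}L\delta_1\le N^{-1/10}<1/L$. Since $\mathcal E$ is continuous and $\mathcal E(0)=0$, the bound holds up to $\tau=L$.
\end{proof}

\subsection{Discretization}
Fix $t\in(0,L]$, and put $p=\lceil16\Lambda L\rceil$, $h=t/p$ and $\nu=e^{-p}$. Let $z_1,\dots,z_p$ be independent $\mathcal N(0,I/N)$ vectors, independent of $(B,y_0)$. Within this section, define a slightly kicked trajectory by
\begin{equation}\label{eq:kick}
x_0=y_0,\qquad w_l=\nu^{-1}\Phi_h(x_{l-1})+z_l,\qquad x_l=w_l/|w_l|,\qquad l=1,\dots,p.
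\end{equation}
Outside a negligible event all $|z_l|\le2$, and then (F1) gives
\begin{equation}\label{eq:close}
|\Phi_r(x_l)-y_{lh+r}|\le e^{-p/2},\qquad0\le l\le p,\quad0\le r\le h.
\end{equation}

Let $\mathcal S=\mathrm{Sym}_N\oplus\R^p$, and let $\mathbf n_1,\dots,\mathbf n_p$ be the standard basis of the second summand. Extend $B$ linearly to $\mathcal S$ by $B\mathbf n_l=z_l$. An element of $\mathcal S$ acts on $\R^N$ through its matrix part. With this convention \eqref{eq:cov} remains valid.

A \emph{list} consists of a unit vector $\eta$, its \emph{root}, and a sequence of pairs $(Q,v)\in\mathcal S\times\R^N$. We call $Q$ a \emph{query} and $v$ its \emph{answer}. Let $S$ be the span of the queries, and $V$ the span of the root and the answers. A further pair $(Q,v)$ is \emph{adapted} to a random list if
\begin{itemize}
\item $Q$ and $v-BQ$ are measurable functions of the root and the answers of the list;
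\item $V$ contains $v-BQ$ and the range of $Q$.
\end{itemize}

\begin{lem}\label{lem:cond}
Consider a list of at most $2p^2$ pairs, each adapted to its predecessors, whose root is independent of $(G,z)$. Let $(Q,v)$ and $(Q',v')$ both be adapted to this list. Then, outside a negligible event, for all $\alpha,\alpha'\in\R$,
\begin{equation}\label{eq:iso}
\Big|\,|P_V^\perp(\alpha v+\alpha'v')|-|P_S^\perp(\alpha Q+\alpha'Q')|\,\Big|\le\delta\,|P_S^\perp(\alpha Q+\alpha'Q')|.
\end{equation}
\end{lem}

\begin{proof}
Condition on the root and the answers. By induction on the length of the list, $(G,z)$ then has the Gaussian law conditioned on the restriction of $B$ to $S$, with $S$ regarded as fixed.

Let $\tilde E$ be the span of $P_S^\perp Q$ and $P_S^\perp Q'$. Every element of $S+\tilde E$ annihilates $V^\perp$. Hence, by \eqref{eq:cov}, the variables $\ip u{BM}$ with $u\in V^\perp$ and $M\in\tilde E$ are uncorrelated with the restriction of $B$ to $S$. Their own covariance is $N^{-1}\ip u{u'}\ip M{M'}$.

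So, conditionally, $P_V^\perp B:\tilde E\to V^\perp$ is a matrix of independent $\mathcal N(0,1/N)$ entries, with at most two columns and $N-O(p^2)$ rows. Its singular values lie in $[1-\delta,1+\delta]$ except with probability $e^{-cN\delta^2}$. Since $BS\subset V$, it maps $P_S^\perp Q$ to $P_V^\perp v$, and $P_S^\perp Q'$ to $P_V^\perp v'$.
\end{proof}

For a unit vector $x$, put $x^{(k)}=\partial_s^k\Phi_s(x)|_{s=0}$. For $k\ge1$ let
\[
Q_k(x)=\sum_{i=0}^{k-1}\binom{k-1}i\,x^{(i)}\otimes x^{(k-1-i)},\qquad\text{so that}\qquad x^{(k)}=BQ_k(x).
\]
We call $(Q_k(x),x^{(k)})$ the $k$-th \emph{jet pair} at $x$.

Fix $1\le j\le p$ and $r\in[0,h]$, and take the root $\eta=\Phi_r(x_{j-1})$. The \emph{head} consists of the first $p+1$ jet pairs at $\eta$. The \emph{tail} consists, for $l=j,\dots,p$ in turn, of the pair $(\mathbf n_l,w_l)$ followed by the first $p$ jet pairs at $x_l$. The tail does not depend on $r$. Denote its length by $n_j\le p(p+1)$.

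The \emph{state} $(k,i)$ is the list made of the first $k$ pairs of the head and the first $i$ pairs of the tail. The states form a rectangular lattice, in which a horizontal edge adds a head pair and a vertical edge adds a tail pair. For $r<h$, a state is \emph{allowed} if $i=0$ or $k\ge p-1$. For $r=h$, all states are allowed.

\begin{lem}\label{lem:good}
Outside a negligible event, the following holds for all $j$ and all $r\in[0,h]$.
\begin{itemize}
\item[(a)] At each allowed state, \eqref{eq:iso} holds with $2\delta$ in place of $\delta$ for the one or two pairs that lead to an allowed state.
\item[(b)] In the state $(p+1,n_j)$, each query is at distance at least $e^{-3p}$ from the span of the earlier queries. Each answer is at distance at least $e^{-3p}$ from the span of the root and the earlier answers.
\end{itemize}
\end{lem}

\begin{proof}
First fix $j$ and $r$. The lists are functions of $(G,\eta,w_j,\dots,w_p)$. Define a reference law for these variables as follows. The root $\eta$ is uniform and independent of $(G,z)$. In \eqref{eq:kick}, the vectors $\Phi_h(x_{j-1})=\Phi_{h-r}(\eta)$ and $\Phi_h(x_l)$, $l\ge j$, are replaced by their Taylor polynomials in time of degree $p-1$, based at $\eta$ and $x_l$ respectively. Under this law, Lemma \ref{lem:cond} applies at every allowed state. When $r=h$, this uses that the first Taylor polynomial is just $\eta$.

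We compare the true law with the reference law. The kicks preserve the uniform measure, so by (F3) the true density of $\eta$ given $G$ is at most $e^{\Lambda L\sqrt N}$. Given $(G,\eta)$, the sequence $(w_l)$ is under both laws a Markov chain with Gaussian transitions of covariance $I/N$. By (F2), the means of the transitions differ by at most $3\cdot8^{-p}/\nu\le e^{-p}$. The likelihood ratio of the chains thus has second moment at most $\exp(pNe^{-2p})\le2$. Consequently \eqref{eq:iso} holds at all allowed states outside an event that is negligible for the true law.

Next we deduce (b), with the better bound $e^{-2p}$. Let $x$ be $\eta$ or one of the $x_l$, $l\ge j$. Let $d_k$ be the distance of $x^{(k)}$ from the span of the vectors preceding it, where $x_l^{(0)}=x_l$ takes the place of $w_l$. For $x=\eta$ we have $d_0=1$. For $x=x_l$ we have $d_0\ge\nu/4$, by \eqref{eq:iso}, since $\mathbf n_l$ is orthogonal to the earlier queries and $|w_l|\le2/\nu$. Let $e$ be the normalized residual of $x^{(k)}$. All queries before $Q_{k+1}(x)$ annihilate $e$, whereas $Q_{k+1}(x)e=d_kx$. So $Q_{k+1}(x)$ is at distance at least $d_k$ from their span, and \eqref{eq:iso} gives $d_{k+1}\ge d_k/2$. All the distances are therefore at least $\nu2^{-p-3}\ge e^{-2p}$.

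Finally, take a union bound over $j$ and over a grid of values of $r$ with mesh $e^{-p^4}$, containing $0$ and $h$. By (F2), all queries and answers, and their derivatives in $r$, are bounded by $p^{O(p)}$. At grid points, both complete families have Gram determinant at least $e^{-O(p^3)}$. Their smallest singular values are thus at least $e^{-O(p^3\log p)}$. Between neighbouring grid points, all residuals consequently change by at most $e^{-p^4+O(p^3\log p)}$. This is much smaller than $\delta$ times those singular values, so (a) and (b) hold for every $r$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:K}}
We work on the event of Lemma \ref{lem:good}.

\smallskip\noindent\emph{Step 1: Gram--Schmidt isometries.}
An edge from a state with spans $(S,V)$, adding the pair $(Q,v)$, carries the two unit vectors
\[
\tilde e=P_S^\perp Q/|P_S^\perp Q|,\qquad e=P_V^\perp v/|P_V^\perp v|.
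\]
A monotone path of allowed states from $(0,0)$ to $(p+1,n_j)$ defines an isometry from the span of all queries into $\eta^\perp$, by sending $\tilde e$ to $e$ on each of its edges.

Suppose that two paths differ only in the way they go around one square. Their isometries agree on the orthogonal complement of the plane spanned by $P_S^\perp Q$ and $P_S^\perp Q'$, where $(S,V)$ belongs to the lower left corner. On this plane consider the linear map $P_S^\perp Q\mapsto P_V^\perp v$, $P_S^\perp Q'\mapsto P_V^\perp v'$. Its singular values are $1+O(\delta)$. In the bases given by either path it is triangular with positive diagonal, so its matrix is $I+O(\delta)$. Hence the two isometries differ by $O(\delta)$ in operator norm.

Let $U=U_{j,r}$ be the isometry of the \emph{main path}
\[
(0,0)\to(p,0)\to(p,n_j)\to(p+1,n_j).
\]
Every edge with $i=0$, and every edge in the strip $k\ge p-1$, lies on a path that differs from the main path by $O(p^2)$ squares. On all these edges,
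\begin{equation}\label{eq:edge}
|U\tilde e-e|\lesssim p^2\delta.
\end{equation}
The query $Q^*=Q_1(x_p)=x_p\otimes x_p$ belongs to every tail. We shall follow the unit vector
\[
u_j(r)=U_{j,r}Q^*.
\]

\smallskip\noindent\emph{Step 2: differentiation in $r$.}
Number the states of the main path by $\ell=0,1,\dots$, and consider $1\le\ell\le p+n_j$. Let $\tilde e_\ell,e_\ell$ be the vectors of the $\ell$-th edge. Let $\tilde P_\ell,P_\ell$ be the projections onto the two spans of the $\ell$-th state, say $(k,i)$.

The horizontal edges $(k-1,i)\to(k,i)\to(k+1,i)$ satisfy \eqref{eq:edge}. Denote their vectors by $\tilde e^-,e^-$ and $\tilde e^+,e^+$, and the lengths of the corresponding residuals by $\tilde d^-,d^-$ and $\tilde d^+,d^+$. The range of $P_\ell$ is spanned by $\eta,\dots,\eta^{(k)}$ and by vectors independent of $r$. Of these, only $\eta^{(k)}$ has a derivative outside the range, and the normal part of that derivative is $d^+e^+$. The dual basis vector of $\eta^{(k)}$ is $e^-/d^-$. The same reasoning applies to the queries, because $\partial_rQ_k(\eta)=Q_{k+1}(\eta)$. Therefore
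\[
\dot P_\ell=\kappa_\ell(e^+\otimes e^-+e^-\otimes e^+),\qquad
\dot{\tilde P}_\ell=\tilde\kappa_\ell(\tilde e^+\otimes\tilde e^-+\tilde e^-\otimes\tilde e^+),
\]
with $\kappa_\ell=d^+/d^-$ and $\tilde\kappa_\ell=\tilde d^+/\tilde d^-$. By Lemma \ref{lem:good}(a), $\tilde\kappa_\ell=(1+O(\delta))\kappa_\ell$. With \eqref{eq:edge}, this gives
\begin{equation}\label{eq:inter}
\|\dot P_\ell U-U\dot{\tilde P}_\ell\|\lesssim p^2\delta\,\kappa_\ell
\end{equation}
on the domain of $U$. For $\ell=0$ we have $P_0=\eta\otimes\eta$ and $\tilde P_0=0$.

Now $u_j=\sum_\ell\ip{Q^*}{\tilde e_\ell}e_\ell$, while $Q^*=\sum_\ell\ip{Q^*}{\tilde e_\ell}\tilde e_\ell$ does not depend on $r$. Differentiate both identities, apply $U$ to the second, and subtract. The result is
\[
\dot u_j=\sum_\ell\ip{Q^*}{\tilde e_\ell}\big(\dot e_\ell-U\dot{\tilde e}_\ell\big).
\]
We have $\dot e_\ell=(\dot P_\ell-\dot P_{\ell-1})e_\ell$, and likewise for $\tilde e_\ell$. The only term not covered by \eqref{eq:inter} comes from $-\dot P_0e_1=-|\dot\eta|\eta$, and it contributes $-\ip{u_j}{\dot\eta}\eta=A(\eta)u_j$. Thus
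\begin{equation}\label{eq:par}
|\dot u_j-A(\eta)u_j|\lesssim p^2\delta\sum_\ell\kappa_\ell.
\end{equation}

\smallskip\noindent\emph{Step 3: total curvature.}
The curvatures $\kappa_\ell$ may be very large, but we claim that
\begin{equation}\label{eq:crofton}
\int_0^h\kappa_\ell\,dr\lesssim p^3\log p.
\end{equation}
Let $\omega(r)$ be the exterior product of the root and the answers of the $\ell$-th state. Its derivative is obtained by replacing $\eta^{(k)}$ by $\eta^{(k+1)}$, so $\kappa_\ell$ is the speed of the curve $\omega/|\omega|$. By (F2), $\omega$ is holomorphic on $|r|\le2h$ and bounded there by $e^{O(p^3\log p)}$. By Lemma \ref{lem:good}(b), $|\omega(0)|\ge e^{-O(p^3)}$.

Keep $\omega$ fixed, and let $f(r)=\sum_I\xi_I\omega_I(r)$ with independent real standard Gaussian variables $\xi_I$. By Crofton's formula \cite{EK}, the length of $\omega/|\omega|$ on $[0,h]$ is $\pi$ times the expected number of zeros of $f$ in $[0,h]$. By Jensen's formula, the number of zeros is at most
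\[
\frac1{\log2}\Big(\frac1{2\pi}\int_0^{2\pi}\log|f(2he^{i\theta})|\,d\theta-\log|f(0)|\Big).
\]
Since $\E\log|f(r)|\le\log|\omega(r)|$ and $\E\log|f(0)|=\log|\omega(0)|-O(1)$, the claim follows.

\smallskip\noindent\emph{Step 4: crossing a kick.}
For $j=p+1$ and $r=0$, use the root $x_p$ and the empty tail, so that $u_{p+1}(0)=x_p^{(1)}/|x_p^{(1)}|$. We claim that, outside a further negligible event,
\begin{equation}\label{eq:jump}
|u_j(h)-u_{j+1}(0)|\lesssim p^3\delta,\qquad j=1,\dots,p.
\end{equation}
At $r=h$ all $O(p^3)$ squares are allowed. Up to an error $O(p^3\delta)$, we may therefore compute $u_j(h)$ along the path that runs through the tail first.

This tail consists of $(\mathbf n_j,w_j)$, followed by exactly the pairs that define $u_{j+1}(0)$. The query $\mathbf n_j$ is orthogonal to all the others, so it does not affect their Gram--Schmidt vectors. For the answers, the only difference is that the initial span $\R x_j$ is replaced by
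\[
\operatorname{span}(\eta,w_j)=\R x_j\oplus\R\zeta,
\]
where $\eta=\Phi_h(x_{j-1})$ and $\zeta$ is the normalized component of $\eta$ orthogonal to $x_j$.

Let $V'$ be the span of $x_j$ and the answers defining $u_{j+1}(0)$. It has dimension $O(p^2)$ and is a function of $(G,x_j,z_{j+1},\dots,z_p)$. If $\eta$ were uniform and independent of $G$, then by rotation invariance $\zeta$ would be uniform on the unit sphere of $x_j^\perp$ given these variables. The event $|P_{V'}\zeta|>\delta$ would then be negligible, and by (F3) it is negligible for the true law as well.

Suppose that $|P_{V'}\zeta|\le\delta$, and let $e\in V'$ be one of the Gram--Schmidt vectors. Adjoining $\zeta$ replaces $e$ by the normalization of $e-\ip e{\zeta'}\zeta'/|\zeta'|^2$, where $\zeta'$ is the residual of $\zeta$ with respect to the vectors before $e$. Here $|\zeta'|\ge1/2$ and $|\ip e{\zeta'}|\le\delta$. So each of the $O(p^2)$ vectors moves by $O(\delta)$, which proves \eqref{eq:jump}.

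\smallskip\noindent\emph{Step 5: conclusion.}
By \eqref{eq:close}, we may replace $A(\eta)$ in \eqref{eq:par} by $A(y_{(j-1)h+r})$, with an error $O(e^{-p/2})$. The propagator is orthogonal, so the errors simply add. There are $p$ intervals, with $O(p^2)$ curvatures on each. Hence \eqref{eq:par}, \eqref{eq:crofton} and \eqref{eq:jump} give
\[
|u_{p+1}(0)-O_{t,0}\,u_1(0)|\lesssim\delta p^8\log p.
\]
Lemma \ref{lem:cond} for a list without pairs, together with (F3), shows that $|\dot y_0|$ and $|\dot y_t|$ are $1+O(\delta)$ outside a negligible event. By \eqref{eq:close}, $u_{p+1}(0)=\dot y_t+O(\delta)$. Also $U_{1,0}$ is an isometry that maps $y_0\otimes y_0$ to $\dot y_0/|\dot y_0|$. Therefore, with errors $O(\delta p^8\log p)$,
\[
K(t,0)\approx\ip{u_1(0)}{\dot y_0}\approx\ip{x_p\otimes x_p}{y_0\otimes y_0}\approx q(t,0)^2.
\]
This proves Proposition \ref{prop:K}, and with it Theorem \ref{thm:long}. \qed

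\section{Weak convergence}\label{sec:weak}

We now prove Theorem \ref{thm:main}. After localizing, we show that the coupled unresolved modes are a Gaussian process plus a linear response. We then pass to the limit in the equation for $X^\eps$.

\subsection{Localization}
Multiply $F,\sigma,g_0,g_1$ by a smooth compactly supported function of $x$ that equals one on $\{|x|\le R+1\}$. This changes neither $X^\eps$ nor $\bar X$ before they reach $\{|x|\ge R\}$. Suppose that the theorem holds for the modified coefficients. Then the upper limit of the probability that $X^\eps$ reaches this set is at most $\PP\{\sup_{t\le T}|\bar X_t|\ge R\}$, which tends to zero as $R\to\infty$ by (A3). So we may assume that the coefficients have compact support.

Take two solutions $X^\eps,X'^\eps$ with the same $B$ and independent initial values. We have
\[
\E\big[\E[\psi(X^\eps)\mid B]^2\big]=\E[\psi(X^\eps)\psi(X'^\eps)].
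\]
It thus suffices to show that $(X^\eps,X'^\eps)$ converges in law to two independent copies of $\bar X$.

We use the fast time $s=t/\eps^2\in[0,T_\eps]$, where $T_\eps=T/\eps^2$, and write
\[
x(s)=X^\eps_{\eps^2s},\qquad a(s)=\Pi Y^\eps_{\eps^2s},\qquad g(s)=\varphi(\eps s)+g_0(x(s))+g_1(x(s))a(s).
\]
In both cases of the theorem $N^{-1/100}=o(\eps^2)$, so $T_\eps\le L$ for small $\eps$.

\subsection{Gaussian approximation of the unresolved modes}
Let $(\gamma(s))_{s\in\R}$ denote a centred stationary Gaussian process in $\R^m$ with covariance $C(s-s')I$.

\begin{prop}\label{prop:gle}
On a suitable probability space,
\begin{equation}\label{eq:gle}
a=\gamma+\eps\,C*g+e,\qquad\eps^{-1}\sup_{s\le T_\eps}|e(s)|\to0\quad\text{in probability}.
\end{equation}
The same holds simultaneously for the second solution, with an independent copy $\gamma'$ of $\gamma$.
\end{prop}

\begin{proof}
Let $y_s,y_s'$ be the trajectories of $\Phi$ started at the two initial values divided by $\sqrt N$. By rotation invariance, we may replace $\Pi$ by $(\Gamma\Gamma^*)^{-1/2}\Gamma$, where $\Gamma$ is an independent $m\times N$ standard Gaussian matrix.

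\smallskip\noindent\emph{The free motion.}
Given $B$, the vectors $y_s$ and $y'_{s'}$ are independent. By (F3) and a union bound over a grid, $|\ip{y_s}{y'_{s'}}|\le N^{-1/10}$ for all $s,s'\le L$, outside a negligible event. Condition on $(B,y_0,y_0')$ such that this bound holds and both trajectories satisfy the estimate of Theorem \ref{thm:long}. Then $(\Gamma y,\Gamma y')$ is Gaussian, with covariance uniformly within $N^{-1/10}$ of that of $(\gamma,\gamma')$.

Restrict both pairs to a grid of mesh $N^{-0.05}$ in $[0,L]$, which has $O(N^{0.06})$ points. The covariance matrices differ by $O(N^{-0.04})$ in operator norm. Their square roots therefore differ by $O(N^{-0.02})$. Applying the two square roots to one standard Gaussian vector couples the processes on the grid, with expected maximal error $O(N^{-0.02}\sqrt{\log N})$. Extend the coupling to all times by conditional laws.

The oscillation of a function $f$ between grid points is at most $(N^{-0.05}\int_0^L|\dot f|^2)^{1/2}$. For our processes this has expectation $O(N^{-0.02})$, because $|\dot y|\le\Lambda$ and $C''(0)=-1$. Also $\Gamma\Gamma^*/N=I+O(N^{-1/2})$ in probability. Hence, with probability tending to one,
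\[
\sup_{s\le L}|\sqrt N\,\Pi y_s-\gamma(s)|\le N^{-1/100}=o(\eps^2),
\]
and likewise for $y'$. In case (ii) we have $a=\sqrt N\,\Pi y$, and the proof is complete.

\smallskip\noindent\emph{The response.}
In case (i) we have $e^{O(T_\eps)}=N^{o(1)}$ and $1/\eps=N^{o(1)}$. The following bounds hold uniformly on $[0,T_\eps]$, with probability tending to one. The difference $\rho(s)=N^{-1/2}Y^\eps_{\eps^2s}-y_s$ solves
\[
\dot\rho=2B(y,\rho)+B(\rho,\rho)+\eps N^{-1/2}\Pi^*g,\qquad\rho(0)=0.
\]
Here $\ip\rho{B(\rho,\rho)}=0$ and $|g|\lesssim1+|\gamma|+\sqrt N|\rho|$. Gronwall's lemma gives $|\rho|\le N^{-1/2+o(1)}$, and so $|g|\le N^{o(1)}$. With $J(s,u)=D\Phi_{s-u}(y_u)$, Duhamel's formula yields
\[
a(s)=\sqrt N\,\Pi y_s+\eps\int_0^s\Pi J(s,u)\Pi^*g(u)\,du+O(N^{-1/2+o(1)}).
\]
It remains to prove that
\begin{equation}\label{eq:fdt}
\Pi J(s,u)\Pi^*=C(s-u)I+O(N^{-1/10}),\qquad0\le u\le s\le T_\eps.
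\end{equation}
Both sides are $N^{o(1)}$-Lipschitz in $(s,u)$. So it is enough to prove \eqref{eq:fdt} outside a negligible event for each fixed pair. We use L\'evy's concentration inequality: on the unit sphere or on $SO(N)$, a $\lambda$-Lipschitz function deviates from its mean by more than $\theta$ with probability at most $2e^{-cN\theta^2/\lambda^2}$.

The mean of $\Pi J\Pi^*$ over $\Pi$ is $N^{-1}(\tr J)I$, and $\|J\|\le N^{o(1)}$. Thus $\Pi J\Pi^*=N^{-1}(\tr J)I+O(N^{-1/8})$ outside a negligible event. Next fix $B$, put $\Psi=\Phi_{s-u}$, and consider
\[
\chi(y)=N^{-1}\tr D\Psi(y)-\ip{\Psi(y)}y.
\]
The first two derivatives of $\Psi$ have norm at most $N^{o(1)}$, so $\chi$ is $N^{o(1)}$-Lipschitz on the unit sphere. The divergence theorem on the sphere states that
\[
\int\big(\tr D\Psi(y)-\ip y{D\Psi(y)y}\big)\,dy=(N-1)\int\ip{\Psi(y)}y\,dy.
\]
So the mean of $\chi$ is $O(N^{-1+o(1)})$. By concentration and (F3), $|\chi(y_u)|\le N^{-1/8}$ outside a negligible event. This says that $N^{-1}\tr J(s,u)=\ip{y_s}{y_u}+O(N^{-1/8})$, and Theorem \ref{thm:long} gives \eqref{eq:fdt}.
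\end{proof}

\subsection{Weak convergence of solutions}
The next proposition finishes the proof of Theorem \ref{thm:main}. Its first step is a simple case of the rough Breuer--Major theorem; see \cite{GLS,EKP} for general results of this kind.

\begin{prop}\label{prop:hom}
Let $C$ be any continuous, integrable, positive definite even function with $C(0)=1$, and define $\tau_1,\tau_2$ by \eqref{eq:tau}. If \eqref{eq:X} and \eqref{eq:gle} hold, then $X^\eps\to\bar X$ in law. Two solutions with independent $\gamma,\gamma'$ converge jointly to independent copies of $\bar X$.
\end{prop}

\begin{proof}
We use the following facts about rough paths \cite[Chapters 3, 8, 9]{FH}, \cite[Section 9.4]{FV}.
\begin{itemize}
\item For smooth compactly supported or constant vector fields, the solution map from geometric $2/5$-H\"older rough paths to $C^{2/5}$ is continuous, and bounded on bounded sets.
\item It sends Brownian motion with its L\'evy area to the Stratonovich solution.
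\item A path in $C^{2/3}$ can be adjoined to the driver by Young integration. This operation is also continuous, and bounded on bounded sets.
\end{itemize}

\smallskip\noindent\emph{The driver.}
Let $H=(\gamma^k,\ \gamma^k\gamma^\ell-\delta_{k\ell})_{k,\ell}$ and $\Xi_t=\eps\int_0^{t/\eps^2}H(s)\,ds$. By Wick's formula, a joint cumulant of components of $H(s_1),\dots,H(s_n)$ is a sum, over connected graphs, of products of factors $C(s_i-s_j)$. Keep a spanning tree of each graph, and bound the other factors by one. This shows that the cumulants of $\Xi$ of order $n\ge3$ are $O(\eps^{n-2})$. Computing covariances, we find that the finite-dimensional distributions of $\Xi$ converge to those of
\[
\big(\sqrt{2\tau_1}\,W^k,\ \sqrt{\tau_2}\,(\bar W^{k\ell}+\bar W^{\ell k})\big)_{k,\ell}.
\]

In each Wick graph for the covariance of $H^i(s_1)H^j(s_2)$ and $H^i(s_3)H^j(s_4)$, both $s_3$ and $s_4$ are connected to $\{s_1,s_2\}$. This covariance is therefore integrable in $(s_3,s_4)$, uniformly in $(s_1,s_2)$. For any bounded measurable $\mathcal D\subset\R^2$, it follows that
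\begin{equation}\label{eq:var}
\operatorname{Var}\Big(\eps^2\iint_{\eps^{-2}\mathcal D}H^i(s_1)H^j(s_2)\,ds_1ds_2\Big)\lesssim|\mathcal D|.
\end{equation}
On an interval of length $\theta$, the increment of $\Xi$ has $L^2$ norm $O(\theta^{1/2})$. The matrix of iterated integrals has a symmetric mean of size $O(\theta)$, and by \eqref{eq:var} its $L^2$ norm is $O(\theta)$. Gaussian hypercontractivity gives the same bounds in every $L^n$. By Kolmogorov's criterion, the lift of $\Xi$ is tight in the $2/5$-H\"older rough path topology.

The area of $\Xi$ differs from that of its piecewise linear interpolation of mesh $\theta$ by the sum of the areas over the cells. This sum is centred, and by \eqref{eq:var} its variance is $O(\theta)$, uniformly in $\eps$. So the limiting area is the L\'evy area.

\smallskip\noindent\emph{The drift.}
Put $b=(a-\gamma)/\eps$ and $\|f\|_n^n=\eps^2\int_0^{T_\eps}|f|^n$. By \eqref{eq:gle} and Young's inequality,
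\[
\|b\|_8\lesssim1+\|\gamma\|_8+\eps\|b\|_8+\eps^{-1}\sup|e|,
\]
so $\|b\|_8$ is bounded in probability. By (A2), equation \eqref{eq:X} can be written as
\begin{equation}\label{eq:rde}
dX^\eps=\bar F(t,X^\eps)\,dt+\sum_k\sigma(X^\eps)\mathbf f_k\,d\Xi^k+\sum_{k,\ell}\beta_{k\ell}\,d\Xi^{k\ell}+d\mathcal R,
\end{equation}
where $\mathcal R_0=0$ and, with $\gamma$ and $b$ evaluated at $t/\eps^2$,
\[
\dot{\mathcal R}=\sigma(X^\eps)b+2\beta(\gamma,b)+\eps\beta(b,b)-(\bar F-F)(t,X^\eps).
\]
Thus $\dot{\mathcal R}$ is bounded in $L^4(0,T)$, and $\mathcal R$ in $C^{3/4}$, in probability. It follows that $X^\eps$ is bounded in $C^{2/5}$ in probability.

Define $\hat\gamma(s)=\int_0^\infty C(u)\gamma(s-u)\,du$ and $\hat\varphi=C*\varphi(\eps\,\cdot)$. In \eqref{eq:gle}, truncate the integrable kernel $C$ at a large fixed lag, and use the H\"older bound to freeze $x$ over that lag. This gives
\[
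\big\|b-\tau_1g_0(x)-\hat\varphi-g_1(x)\hat\gamma\big\|_2\to0\qquad\text{in probability}.
\]
Note that $\E[\gamma^k(s)\hat\gamma^\ell(s)]=\tau_2\delta_{k\ell}$. Up to an error tending to zero in $L^1(0,T)$, the function $\dot{\mathcal R}$ is therefore a finite sum of terms $\vartheta(X^\eps_t)Z(t/\eps^2)$. Here $\vartheta$ is bounded and Lipschitz, and $Z$ is one of
\[
\hat\varphi^k,\qquad\gamma^k,\qquad\hat\gamma^k,\qquad\gamma^k\hat\varphi^\ell,\qquad\gamma^k\hat\gamma^\ell-\tau_2\delta_{k\ell}.
\]
In each case $Z$ has bounded second moments, and $\eps^2\int_0^{t/\eps^2}Z\to0$ in probability. For $\hat\varphi$ this follows from (A1). The other processes are centred, and their covariances are dominated by integrable functions of the time difference.

Freezing $X^\eps$ on a fine partition of $[0,T]$ now shows that $\mathcal R\to0$ uniformly, in probability. By interpolation, $\mathcal R\to0$ in $C^{2/3}$. Both assertions follow from \eqref{eq:rde} and the continuity of the solution map.
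\end{proof}

\section{Application to Climate Models}\label{sec:clim}

Consider \eqref{eq:iX}, \eqref{eq:iY} with $B^2_{22}=N^{-1/2}B$ and the initial values of Section \ref{sec:not}. The other coefficients are fixed, and involve only the first $m$ unresolved modes. Let $F^1$ be smooth. Let $f^2$ be bounded and continuous, with a time average $\bar f=\lim_{t\to\infty}t^{-1}\int_0^tf^2$. We take $B^1_{22}$ symmetric, and assume for all $x\in\R^d$ and $a\in\R^m$ that
\begin{itemize}
\item[(\textbf{C1})] $\ip{B^1_{11}(x,x)}x=0$ and $\ip{B^1_{12}(x,a)}x+\ip{B^2_{11}(x,x)}a=0$;
\item[(\textbf{C2})] $\sum_kB^1_{22}(\mathbf f_k,\mathbf f_k)=0$.
\end{itemize}
Condition (C1) holds whenever the quadratic terms conserve energy. Condition (C2) is the usual centring condition \cite{MTV1,AFP}. The system has the form \eqref{eq:X}, \eqref{eq:Y}, with
\begin{gather*}
F(t,x)=F^1_t+A^1_1x+B^1_{11}(x,x),\qquad\sigma(x)=A^1_2+B^1_{12}(x,\cdot),\qquad\beta=B^1_{22},\\
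\varphi=f^2-\bar f,\qquad g_0(x)=\bar f+A^2_1x+B^2_{11}(x,x),\qquad g_1(x)=A^2_2+B^2_{12}(x,\cdot).
\end{gather*}
By the \emph{closed system} we mean the one obtained through the substitution \eqref{eq:closure}, with $Y_0$ standard Gaussian and independent of the noise.

\begin{thm}\label{thm:climate}
Assume (C1) and (C2), and let $\eps\downarrow0$ with $\eps^2\log N\to\infty$.
\begin{itemize}
\item[(i)] Equation \eqref{eq:limit} has a global solution $\bar X$. The climate variables of the deterministic system converge to $\bar X$ in the sense of Theorem \ref{thm:main}.
\item[(ii)] The climate variables of the closed system converge in law to the solution of \eqref{eq:limit} with $(\tau_1,\tau_2)$ replaced by $(1/\mu,1/(2\mu))$.
\item[(iii)] For $\mu=1/\tau_1$, the two reduced equations agree in all terms not containing $B^1_{22}$. The drift and the noise covariance generated by $B^1_{22}$ are larger for the deterministic system, by the factor $2\tau_2^2\ge\pi^2/8$.
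\end{itemize}
\end{thm}

\begin{proof}
By (C1), $g_0(x)=-\sigma(x)^*x+\lambda(x)$ for an affine map $\lambda$. Hence
\[
\ip{\sigma(x)g_0(x)}x=-|\sigma(x)^*x|^2+\ip{\lambda(x)}{\sigma(x)^*x}\le\tfrac14|\lambda(x)|^2.
\]
Also $\ip{F(t,x)}x\lesssim1+|x|^2$. The remaining drift terms, including the Stratonovich correction, are affine, and so are the noise coefficients. Thus $1+|x|^2$ is a Lyapunov function for any positive values of $\tau_1,\tau_2$. This proves (A3), and (i) follows from Theorem \ref{thm:main}.

For the closed system, variation of constants gives \eqref{eq:gle} with $C(s)=e^{-\mu|s|}$ and $e=0$. So (ii) follows from localization and Proposition \ref{prop:hom}.

For $\mu=1/\tau_1$, the ratio in (iii) is $2\mu\tau_2$. By Proposition \ref{prop:C} it equals $2\tau_2^2$, and is at least $\pi^2/8$.
\end{proof}

\begin{rmk}
No other choice of $\mu$ removes the discrepancy. Take $d=3$, $m=2$ and the energy-conserving coupling
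\[
\dot X=\eps^{-1}(Y^1,\ Y^2,\ Y^1Y^2),\qquad g_0(x)+g_1(x)a=-\big(x^1+\tfrac12x^3a^2,\ x^2+\tfrac12x^3a^1\big),
\]
where superscripts denote coordinates. The limit consists of three independent Ornstein--Uhlenbeck processes, with relaxation rates $\tau_1,\tau_1,\tau_2$. The ratio of the third rate to the first is $\tau_2^2\ge\pi^2/16>0.61$. The closure predicts the ratio $1/2$ for every $\mu$.
\end{rmk}

\end{document}
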